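\documentclass[a4paper,11pt]{amsproc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Unified WRT invariants beyond false theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a Brieskorn homology sphere, the values of Habiro's unified WRT invariant are limits of a false theta function, so they grow polynomially in the order of the root of unity. We prove exponential growth, along a set of orders of positive density, for two topologically defined classes of Haken homology spheres: the toroidal ones that have hyperbolic JSJ pieces, all fibered, and the hyperbolic ones that contain a fibroid. Thus the WRT invariants distinguish each of these manifolds from $S^3$, and none of them has a false theta formula. The proof combines a reciprocity law for $q$-hypergeometric sums in any number of variables with Teichm\"uller theory.
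\end{abstract}

\tableofcontents

\section{Introduction}

Habiro~\cite{Ha} attached to each integral homology sphere $M$ an element $I_M(q)$ of $\varprojlim\Z[q]/((q)_n)$, where $(q)_n=(1-q)\cdots(1-q^n)$. Its values at roots of unity are the Witten--Reshetikhin--Turaev (WRT) invariants of $M$, and $I_{S^3}=1$. For example,
\[
1+q(1-q)I_{\Sigma(2,3,5)}(q)=\sum_{n\ge0}q^n(1-q^n)\cdots(1-q^{2n-1}).
\]
By Lawrence--Zagier~\cite{LZ}, the values of this series are radial limits of a false theta function. Hikami~\cite{Hi1,Hi2} extended this to Brieskorn spheres, and Matsusaka~\cite{Ma} explained how the two descriptions are related inside the unit disc. The conjectures of Hikami left open in \cite{Ma} have since been proved by Lovejoy--Osburn--Storzer~\cite{LOS}.

Two questions lie behind these examples. How far does the false theta description reach? And can $I_M$ be trivial when $M\ne S^3$? The second is Problem 3.108 of Kirby's list (see \cite[Problem 7.1]{Oh1}). Both call for lower bounds on sums that have many variables and much cancellation.

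\subsection{Main results}

A \emph{book} is a compact oriented $3$-manifold made of $I$-bundles over surfaces of negative Euler characteristic (\emph{pages}) and solid tori (\emph{bindings}). Every vertical boundary annulus of a page is glued to a binding. Each binding carries $v$ parallel annuli running $p$ times along it, with $vp\ge3$. Following Culler--Shalen~\cite{CS}, a closed connected incompressible surface in a homology sphere is a \emph{fibroid} if both of its sides are books.

\begin{theorem}\label{main}
Let $M$ be an irreducible integral homology sphere satisfying one of the following.
\begin{itemize}
\item[(A)] $M$ is toroidal, it has a hyperbolic JSJ piece, and all its hyperbolic JSJ pieces fiber over the circle.
\item[(B)] $M$ is hyperbolic and contains a fibroid.
\end{itemize}
Then there are $\kappa>0$ and a set of odd integers $r$ of positive lower density for which some primitive $r$-th root of unity $\zeta$ satisfies $|I_M(\zeta)|\ge e^{\kappa r}$.
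\end{theorem}

A finite radial limit of a false theta function $\sum_{n\ge0}n^j\chi(n)q^{n^2/4P}$, with $\chi$ periodic, at a root of unity of order $r$ is a sum of Bernoulli values of size $O(r^{j+1})$ (see \cite{LZ}). This gives the following.

\begin{corollary}
For $M$ as in Theorem~\ref{main}, $I_M(q)$ is not a Laurent polynomial. In particular, the WRT invariants distinguish $M$ from $S^3$. Moreover, $(1-q)I_M(q)$ is not given at roots of unity by a Laurent polynomial plus radial limits of a linear combination of false theta functions multiplied by powers of $q$.
\end{corollary}

\begin{example}
Class (A) contains the splice of any fibered hyperbolic knot with any nontrivial fibered knot. For (B), attach three solid tori to a thickened pair of pants, with pairwise coprime winding numbers at least $3$. This book is a homology handlebody of genus two. Any homology sphere glued from two such books lies in (B), provided that no binding curve is glued to a binding curve. By \cite{AST}, class (B) also contains every Haken hyperbolic homology sphere of volume less than $3.66$.
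\end{example}

We do not settle Kirby's problem in general. Non-Haken manifolds, and Haken manifolds outside (A) and (B), remain open. Nor do we identify $\kappa$ with a volume.

Let us describe the earlier work that we know. Chen--Yang~\cite{CY} predict exponential growth at $e^{4\pi i/r}$ for hyperbolic manifolds. Precise asymptotics are known for special Dehn fillings, such as those of the figure-eight knot (Ohtsuki~\cite{Oh2}) and long fillings of fundamental shadow links (Shen~\cite{Sh}). Wheeler~\cite{Wh} proved quantum modularity for one closed hyperbolic manifold. These proofs locate a dominant saddle point. Ours only needs the absence of real critical points, so it requires no condition on the size of the gluing maps.

Section~\ref{s2} builds on the reciprocity for $(q)_n$ of Bettin--Drappeau~\cite{BD}, on the evaluation of state integrals by Garoufalidis--Kashaev~\cite{GK}, and on the descendants of Garoufalidis--Zagier~\cite{GZ}. The idea that state integrals decay comes from Andersen--Kashaev~\cite{AK}. Our integrands are built from kernels of the type found by Ponsot--Teschner~\cite{PT}. Their classical limit (Lemma~\ref{FN}) is essentially known from Murakami--Yano~\cite{MY} and Nekrasov--Rosly--Shatashvili~\cite{NRS}.

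Section~\ref{s2} gives a criterion for a finite $q$-hypergeometric sum to grow exponentially. Section~\ref{s3} writes the WRT invariants as such sums, and Section~\ref{s4} verifies the criterion.

\section{Reciprocity for finite $q$-hypergeometric sums}\label{s2}

This section involves no topology. Its goal is Theorem~\ref{criterion}.

\subsection{Finite sums and potentials}

Put $\ee(x)=e^{2\pi ix}$, and let $\cX$ be the set of reduced fractions $a/c$ with $a,c$ odd and $c>0$. It is dense in $\R$ and stable under $x\mapsto x+2$ and $x\mapsto-1/x$. For $x=a/c\in\cX$, write $q^u=\ee(ux)$. Let $\psi_x^{\pm}(n)=(q)_n^{\pm1}$ for $0\le n<c$, and $\psi_x^\pm(n)=0$ otherwise. The functions
\begin{equation}\label{delta}
\delta^+(n)=\psi^+(n+1)-(1-q^{n+1})\psi^+(n),\qquad
\delta^-(n)=(1-q^{n+1})\psi^-(n+1)-\psi^-(n)
\end{equation}
vanish unless $q^{n+1}=1$.

\begin{definition}
A \emph{finite sum} is a function on $\cX$, of period $2$, of the form
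\[
f(x)=\sum_{n\in\Z^d}q^{Q(n)}\ee(\beta\cdot n)\prod_j\psi_x^{\epsilon_j}(\ell_j(n)+m_j),\qquad Q(n)=\tfrac12n^TAn+b\cdot n.
\]
Here $A$ is a symmetric integer matrix, $b,\beta\in\frac12\Z^d$, $\epsilon_j=\pm1$, $m_j\in\Z$, and the $\ell_j$ are finitely many integral linear forms spanning the dual of $\R^d$. The \emph{descendants} of $f$ are obtained by changing $b$, $\beta$ and the $m_j$.
\end{definition}

For real $\theta,y$, put
\[
\Lambda(\theta,y)=\int_{1/2}^{\theta}\log|2\sin(\pi t+iy)|\,dt.
\]
With $\theta_j(\nu)=\ell_j(\nu)+m_j+1$, the \emph{potential} of $f$ is the function of $\nu,y\in\R^d$ given by
\[
V(\nu,y)=-2\nabla Q(\nu)\cdot y+\sum_j\epsilon_j\Big(\Lambda\big(\theta_j(\nu),\ell_j(y)\big)-\big(\theta_j(\nu)-\tfrac12\big)\ell_j(y)\Big).
\]
A \emph{negative contour} is a smooth map $\nu:\R^d\to\R^d$, bounded and with bounded derivative, such that $\sup_yV(\nu(y),y)<0$ and, for some $\eta>0$,
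\begin{equation}\label{adm}
0\le\theta_j(\nu(y))\le1\quad\text{whenever }|\ell_j(y)|\le\eta.
\end{equation}

\begin{theorem}\label{criterion}
Let $f\not\equiv0$ be a $\C[q^{\pm1/2}]$-linear combination of finite sums, each of which has a negative contour. Then there are $\kappa>0$ and a set of odd $c$ of positive lower density such that $|f(a/c)|\ge e^{\kappa c}$ for some $a/c\in\cX$.
\end{theorem}

\begin{lemma}\label{finite}
Finitely many descendants of a finite sum span all its descendants over $\C(q^{1/2})$. Each of the resulting identities holds outside a finite subset of $\cX/2\Z$.
\end{lemma}

\begin{proof}
There are finitely many classes of $(b,\beta)$ modulo integers, so we fix one. Put
\[
u(n,p)=q^{Q(n)}\ee(\beta\cdot n)\prod_j\psi^{\epsilon_j}(\ell_j(n)+p_j).
\]
After a linear change of variables, $u$ is the external product of a Gaussian and of functions of one variable satisfying $(1-q^{n+1})\delta^\pm(n)=0$. These recursions do not depend on $x$, and they define a holonomic module $\mathcal M$ over a quantum torus with ground field $\C(q^{1/2})$.

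The descendants are the values of $u\mapsto\sum_nu(n,0)$ on monomial translates of $u$. This functional kills the images of the operators $q^{p_j}-1$ and of the differences in the $n_i$. After an automorphism of the quantum torus, the quotient of $\mathcal M$ by these images is its direct image to a point. Direct images of holonomic modules are holonomic \cite{Sa} (see also \cite{GL}), so this quotient has finite dimension. A relation in it involves finitely many rational functions and can be specialized away from their poles.
\end{proof}

\subsection{The quantum dilogarithm}

We normalize Faddeev's function \cite{Fa}, with parameter $\tau>0$, by
\[
\Phi(z+\tau)=(1-\ee(z))\Phi(z),\qquad \Phi(z+1)=(1-\ee(z/\tau))\Phi(z),\qquad\Phi(\tau)=1.
\]
Its zeros and poles are real and lie outside $(0,1+\tau)$. It is analytic in $\tau$. In sectors around the two ends of the imaginary axis it is asymptotic to a constant and to a constant multiple of $\ee(z(z-1-\tau)/2\tau)$, locally uniformly for complex $\tau$ near $\R_{>0}$.

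Let $\tau=a/c\in\cX$ and $n,k\in\Z$ satisfy $0<(n+1)\tau-k<1+\tau$. Then $0\le n<c$ is equivalent to $0\le k<a$, and the functional equations give
\begin{equation}\label{one}
\psi_\tau^{\pm}(n)=\psi_{-1/\tau}^{\pm}(k)\,\Phi((n+1)\tau-k)^{\pm1}.
\end{equation}

\begin{lemma}\label{Phi}
Let $\tau\ge2$ and $z=\tau(\theta+iy/\pi)$ with $\theta$ bounded. If $1\le\operatorname{Re}z\le\tau$, or if $|y|$ exceeds a fixed positive number, then
\[
\log|\Phi(z)|=\tau\big(\Lambda(\theta,y)-(\theta-\tfrac12)y\big)+O(\log\tau+|y|).
\]
\end{lemma}

\begin{proof}
Put $\mathcal L(t)=-\operatorname{Li}_2(\ee(t))/2\pi i$, so that $\mathcal L'(t)=\log(1-\ee(t))$ and the main term is $\tau\operatorname{Re}\mathcal L(z/\tau)$. In the strip we have the integral formula of \cite{Wor},
\[
\log\Phi(z)=C(\tau)+\tau\int_\R\mathcal L\Big(\frac{z-\frac12+is}{\tau}\Big)\frac{\pi\,ds}{2\cosh^2\pi s}.
\]
The singularities of $\mathcal L'$ are logarithmic and its growth is linear. This gives the estimate up to $\operatorname{Re}C(\tau)$, which is $O(\log\tau)$ by taking $z=\tau$. Outside the strip, apply the first functional equation a bounded number of times.
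\end{proof}

\subsection{The reciprocity law}

\begin{proposition}\label{rec}
Let $f$ be a finite sum.
\begin{enumerate}
\item Every sufficiently large real number has a neighborhood on which
\begin{equation}\label{receq}
f(\tau)=\sum_{l}W_l(\tau)J_l(-1/\tau)\qquad(\tau\in\cX),
\end{equation}
for finitely many descendants $J_l$ and real analytic functions $W_l$.
\item If $f$ has a negative contour, then a single identity \eqref{receq} holds for all large $\tau\in\cX$, with $W_l(\tau)=O(e^{-\delta\tau})$ for some $\delta>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a cocycle.} Here $\psi^\pm$ and $\delta^\pm$ are taken at $-1/\tau$, and $\tilde q=\ee(-1/\tau)$. For $k\in\Z^d$ and $w\in\C^d$, put $k_j'=\ell_j(k)$, $z_j=\ell_j(w)+(m_j+1)\tau$, $X_i=\ee((w_i+k_i)/\tau)$, and
\[
E_0=\ee\Big(\frac{w^TAw-k^TAk}{2\tau}+\Big(b+\frac\beta\tau\Big)\cdot(w+k)\Big),\qquad
E_j=\psi^{\epsilon_j}(k'_j)\Phi(z_j)^{\epsilon_j}.
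\]
At $w=n\tau-k$ we have $E_0=\ee(\tau Q(n)+\beta\cdot n)$. Let $\sigma_j$ replace $(k_j',z_j)$ by $(k_j'+1,z_j-1)$. Then
\begin{equation}\label{EH}
(\sigma_j-1)E_j=(X^{\ell_j}-1)H_j.
\end{equation}
Here, by \eqref{delta} and with the index $j$ omitted, $H$ is
\[
\Phi(z-1)\Big(\tilde q^{k'+1}\psi^+(k')+\frac{\delta^+(k')}{\ee(\frac{z-1}\tau)-1}\Big)
\quad\text{or}\quad
\frac1{\Phi(z)}\Big(-\tilde q^{k'+1}\psi^-(k'+1)+\frac{\delta^-(k')}{\ee(\frac{z-1}\tau)-1}\Big)
\]
according as $\epsilon=1$ or $\epsilon=-1$.

Let $R=\Z[X_1^{\pm1},\dots,X_d^{\pm1}]$. Let $\cP_j$ be the free $R$-module on the symbols $E_j$ and $\sigma_j^sH_j$ $(s\in\Z)$, on which $\sigma_j$ acts $R$-linearly by \eqref{EH}. Put
\[
\cP=\bigotimes\nolimits_R\cP_j,\qquad E=\bigotimes E_j,\qquad S_i=X^{-Ae_i}\prod_j\sigma_j^{\ell_j(e_i)}.
\]
After multiplication by $E_0$, an element of $\cP$ becomes a function of $(k,w)$, and $S_i$ becomes the shift $(k,w)\mapsto(k+e_i,w-e_i)$. This function is a finite combination of summands of descendants at $-1/\tau$, with \emph{coefficients} that depend only on $w$ and $\tau$.

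Consider the Koszul complex of $\cP$ with differential $\sum_i(S_i-1)\mathbf s_i+\sum_i(X_i-1)\mathbf x_i$, where $\mathbf s_i,\mathbf x_i$ are exterior generators. Since $\cP$ is free over $R$, the second sum has cohomology only in its top degree, namely $\overline\cP=\cP/\sum(X_i-1)\cP$. Hence the coefficient of $\mathbf x_1\cdots\mathbf x_d$ identifies the cohomology in degree $d$ with the $S$-invariants of $\overline\cP$. By \eqref{EH}, the class of $E$ is fixed by every $\sigma_j$. So there is a $d$-cocycle $\omega$, independent of $\tau$, in which this coefficient is $E$.

Let $\omega_i$ be the coefficient of $\mathbf s_1\cdots\mathbf s_i\mathbf x_{i+1}\cdots\mathbf x_d$. The cocycle condition gives
\begin{equation}\label{zig}
(S_i-1)\omega_{i-1}-(X_i-1)\omega_i\in\sum_{l<i}(S_l-1)\cP+\sum_{l>i}(X_l-1)\cP.
\end{equation}
The operator $\rho=X^{-8b+\sum\ell_j}\prod_j\sigma_j^{8m_j+4+2\epsilon_j}$ commutes with the differential and fixes the class of $E$. Thus $(\rho-1)\omega$ is a coboundary, and
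\begin{equation}\label{cob}
(\rho-1)\omega_d\in\sum_i(S_i-1)\cP.
\end{equation}

\emph{Step 2: an estimate.} Let $\Omega$ be any of the finitely many elements of $\cP$ that occur in \eqref{zig} and \eqref{cob}. For a positive $N\in8\Z$ with $N<\tau$, consider the cycle
\[
\Gamma_N=\{(\tau-N)\nu(y)+i\tau y/\pi: y\in\R^d\},
\]
where $\nu$ is the negative contour. On $\Gamma_N$, the arguments of $\Phi$ in the $j$-th factor of $\rho^{N/8}\Omega$ have real part
\[
(\tau-N)\theta_j(\nu(y))+N(\tfrac12-\tfrac{\epsilon_j}4)+O(1).
\]
By \eqref{adm}, they stay away from all zeros and poles once $N$ is large. The function $\Lambda(\theta,y)-(\theta-\frac12)|y|$ is bounded, and its modulus of continuity in $\theta$ is $O(h\log(2/h))$ uniformly in $y$. Lemma~\ref{Phi} therefore bounds the coefficients of $\rho^{N/8}\Omega$ by
\begin{equation}\label{est}
\exp\Big((\tau-N)V(\nu(y),y)-\frac N4\sum_j|\ell_j(y)|+C|y|+CN\log\tau\Big),
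\end{equation}
with $C$ independent of $N$ and $\tau$. The same bound holds within a bounded real distance of $\Gamma_N$. If $0<\tau-N<16$, it also holds with $\nu=0$ and without any hypothesis on $f$. In both cases, the coefficients decay exponentially in $y$ as soon as $N$ is at least a constant $N_0\in8\Z$.

\emph{Step 3: residues.} Take $0<\tau-N<16$, and write $\omega_i'=\rho^{N/8}\omega_i$. Fix a generic $\xi\in(0,1)^d$. Let $\Theta_i$ be the following functional: sum over $k$, integrate $w_l$ over $\xi_l+\sqrt{-1}\,\R$ for $l\le i$, and sum over the points $w_l\in(\xi_l-1,\xi_l)$ with $X_l=1$ for $l>i$. For each $n$, exactly one $k$ puts $n\tau-k$ in this unit box. So \eqref{one} gives $\Theta_0(\omega_0')=f(\tau)$.

Apply $\rho^{N/8}$ to \eqref{zig}, followed by the operations of $\Theta_i$ in all variables except $(k_i,w_i)$. This kills the right side. Now divide by $X_i-1$, sum over $k_i$, and integrate in $w_i$. The term containing $S_i-1$ becomes the difference of the integrals over the two sides of a strip of width one. The residue theorem gives $\Theta_i(\omega'_i)=-\tau\Theta_{i-1}(\omega'_{i-1})$. After a bounded deformation of the cycle, we obtain
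\begin{equation}\label{int}
f(\tau)=(-\tau)^{-d}\sum_k\int_{\Gamma_N}\rho^{N/8}\omega_d\,dw,
\end{equation}
which has the form \eqref{receq}.

For a negative contour, we can decrease $N$ in steps of $8$ down to $N_0$. Indeed, \eqref{est} allows us to move $\Gamma_N$ to $\Gamma_{N-8}$, and the terms on the right of \eqref{cob} integrate to zero. For $N=N_0$ the descendants do not depend on $\tau$, and \eqref{est} gives exponential decay in $\tau$.

Finally, to see analyticity near $\tau_0$, use the cycle for $\tau_0$ multiplied by $\sqrt{\tau/\tau_0}$. For complex $\tau$ the quadratic terms in the exponent remain imaginary, and the linear terms change only slightly. So the integrals converge uniformly near $\tau_0$.
\end{proof}

\subsection{Proof of the criterion}

Proposition~\ref{rec}(2) shows that some descendant is large. We must pass from the descendants to $f$ itself.

\begin{proof}[Proof of Theorem~\ref{criterion}]
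For $y\in\R$, the germs at $y$ of functions on $\cX\setminus\{y\}$ form a vector space over the field of meromorphic germs. Let $\cD_y$ be the span of the descendants of the sums that occur in $f$. By Lemma~\ref{finite}, one finite set of descendants generates every $\cD_y$. Hence $\dim\cD_y\le\dim\cD_0$ on an interval $U$ about $0$.

Put $T_n(x)=-1/(x+n)$, where $n$ is even and large. By Proposition~\ref{rec}(1), we have $T_nU\subset U$ and $\cD_y\subset T_n^*\cD_{T_ny}$ for $y\in U$. Let $G$ be the monoid generated by these $T_n$. Comparing dimensions along the orbit of $0$ gives
\[
\dim\cD_y=\dim\cD_0,\qquad T_n^*\cD_{T_ny}=\cD_y\qquad(y\in G\cdot0).
\]
So the span $\cN$ of the germs at $0$ of the functions $f\circ g$ $(g\in G)$ lies in $\cD_0$. Choose a basis $f_i=f\circ g_i$ of $\cN$, and complete it by descendants $h_l$ to a basis of $\cD_0$. Expanding the descendants of Proposition~\ref{rec}(2) in this basis, we get
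\begin{equation}\label{AB}
f(\tau)=\sum_iA_i(\tau)f_i(-1/\tau)+\sum_lB_l(\tau)h_l(-1/\tau)
\end{equation}
for all large $\tau\in\cX$. The $A_i$ and $B_l$ are analytic. They decay exponentially, because the coefficients of the expansion are meromorphic at $0$.

Fix a very large even $n$. The span of the germs of the $f_i$ and $h_l$ at $T_n0$ contains $\cD_{T_n0}$, whose dimension equals their number. So these germs are independent. The $f_i\circ T_n$ are therefore independent elements of $\cN$, and they form a basis of it. Since $f\in\cN$, equation \eqref{AB} at $\tau=x+n$ forces $B_l=0$ near $n$. By analyticity, $B_l=0$ identically.

Now choose $x_0$ with $f(x_0)\ne0$, and put $\tau=x_0+n$. For every large even $n$, some $i$ satisfies $|f(g_iT_nx_0)|\ge e^{\delta'n}$, with $\delta'>0$ fixed. The denominator of $g_iT_nx_0$ is a nonconstant linear function of $n$, since $g_i(0)\neq\infty$. The theorem follows.
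\end{proof}

\section{WRT invariants as finite sums}\label{s3}

Let $r\ge3$ be odd, $q=\ee(1/r)$, $\{n\}=2\sin(\pi n/r)$, and $\{n\}!=\{1\}\cdots\{n\}$. We use the $SO(3)$ TQFT \cite{BHMV,KL}. Its colors are the integer spins $0\le n\le(r-3)/2$, its twists are $q^{n(n+1)}$, and its $S$-matrix is $S_{nn'}=r^{-1/2}\{(2n+1)(2n'+1)\}$. Its normalized invariant of $M$ is $I_M(q)$. We use one letter for a curve and for its color. A prefactor $\pm$ denotes $-1$ raised to an affine function of the colors.

\subsection{Markings and moves}

A \emph{marking} of a surface is a pants decomposition together with seams. The seams cut each pair of pants into a black and a white hexagon, and the two shades match across the cuffs. A marking gives an orthonormal basis indexed by admissible colorings. It also gives Fenchel--Nielsen coordinates $(L_e,\tau_e)$, with $\tau_e=0$ when the seams meet. Put
\[
\Delta(a,b,c)=\Big(\frac{\{a+b-c\}!\,\{b+c-a\}!\,\{c+a-b\}!}{\{a+b+c+1\}!}\Big)^{1/2}.
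\]
In the following formulas, the admissibility conditions and the summation ranges say exactly that all factorials have arguments in $[0,r)$.

\smallskip
(T) Changing the seams by $m_e$ half twists along the curves $e$ multiplies the basis vectors by $\pm\prod_eq^{m_ee(e+1)/2}$.

\smallskip
(F) In a four-holed sphere with boundary $a,b,c,d$, replace the curve $s$ separating $ab|cd$ by the curve $t$ separating $bc|ad$, keeping the seams. The matrix is
\[
F_{st}=\pm\sqrt{\{2s+1\}\{2t+1\}}\;\prod\Delta\;\sum_z\frac{(-1)^z\{z+1\}!}{\prod_{i=1}^4\{z-T_i\}!\prod_{j=1}^3\{Q_j-z\}!}.
\]
The product of the $\Delta$'s runs over the triples $(s,a,b)$, $(s,c,d)$, $(t,b,c)$, $(t,a,d)$, whose sums are $T_1,\dots,T_4$. Also
\[
Q_1=s+t+a+c,\qquad Q_2=s+t+b+d,\qquad Q_3=a+b+c+d,
\]
and we set $Q_4=0$.

\smallskip
(L) In a one-holed torus with boundary $c$ and pants curve $i$, let $j$ be the closed seam. The Dehn twist along $j$ acts by $U\operatorname{diag}(q^{\pm j(j+1)})U^T$, where
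\[
U_{ij}=\sqrt{\frac{\{2i+1\}\{2j+1\}}{r}}\,\frac{\Delta(i,i,c)}{\Delta(j,j,c)\{c\}!}\sum_k\frac{\{c+k\}!\,\{2i-k\}!}{\{k\}!\,\{2i-c-k\}!}\,q^{(2k+c-2i)(j+\frac12)}.
\]
This is Kirillov's formula \cite{Ki} in orthonormal bases, restricted to integer spins, with a phase depending only on $c$ removed. The sum is a continuous $q$-ultraspherical polynomial of degree $2i-c$ and parameter $q^{c+1}$. With $u=2i+1$, its Jacobi matrix has entries $\big(\{u-c\}\{u+c+1\}/(\{u\}\{u+1\})\big)^{1/2}$, which is the matrix of the curve operator of $j$.

\smallskip
We call $F$ and $U$ \emph{kernels}. We regard (L) as a kernel, then a twist, then a second kernel. Each kernel removes one pants curve and creates another. Since the pants graph is connected \cite{HT}, any two markings are joined by these moves. By inserting moves followed by their inverses, we arrange that every interior curve of the initial marking is removed at least once.

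\subsection{The state sums}\label{sums}

\emph{Case (A).} Every JSJ piece is the mapping torus of a homeomorphism $\phi$ of a bordered surface of negative Euler characteristic. For the Seifert pieces this holds because their bases are orientable and $M$ contains no Klein bottle. Join a marking to its image under $\phi$ by moves. The trace of the product of the matrices, as a function of the boundary colors, is the vector of the piece. These vectors are contracted along the tori by words in $S$ and $\operatorname{diag}(q^{n(n+1)})$.

\emph{Case (B).} Split $I$-bundles over M\"obius bands off the twisted pages until all pages are products. Count the parts split off as \emph{M\"obius bindings}, with $v=1$ and $p=2$. Put mirror markings on the two ends of each page, and join the seams across the bindings. This marks the boundary of each book, and each binding contributes $v$ pants curves.

A coordinate of the vector of a book vanishes unless mirror curves have equal colors and the $v$ curves of each binding have a common color $x$. In that case, up to a power of $S_{00}^{1/2}$ and a root of unity, it is
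\begin{equation}\label{book}
\pm\prod_{\text{bindings}}Z(x)S_{0x}^{-v/2},\qquad
Z(x)=q^{a_0x(x+1)}\sum_{n_1,\dots,n_m}S_{xn_1}S_{n_1n_2}\cdots S_{n_m0}\prod_lq^{a_ln_l(n_l+1)}.
\end{equation}
Here $a_1,\dots,a_m\ge2$ form a continued fraction with numerator $p$. For $p=1$, the sum is just $S_{x0}$.

To see \eqref{book}, glue on the handlebody containing the colored graph. Each vertical annulus becomes a sphere with two marked points, and cutting along it gives a factor $S_{0x}^{-1}$. Each binding becomes a lens space with a colored core, whose invariant is $Z(x)$. Each page cancels the normalizing factors of the basis vector, except for $(S_{0x}/S_{00})^{1/2}$ at each binding curve.

We join the two markings of the fibroid by moves and pair the two vectors.

\begin{proposition}\label{state}
These formulas define a $\C[q^{\pm1/2}]$-linear combination $f\not\equiv0$ of finite sums. For some $C$ and all $a/r\in\cX$ with $r\ge3$,
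\[
r^{-C}|f(a/r)|\le|I_M(\ee(a/r))|\le r^C|f(a/r)|.
\]
\end{proposition}

\begin{proof}
The factors $\Delta^{\pm1}$ occur in pairs. So do the factors $\sqrt{\{2e+1\}}$, except at the bindings, where they cancel $S_{0x}^{-v/2}$. Expand each $\{2e+1\}$ and each entry of $S$ into two powers of $q$.

We keep factorials that cancel, since they record summation ranges, and we insert such pairs for pants that no kernel touches. The color between two consecutive $S$-matrices may be summed over $0\le n<r$, which doubles the sum. We record this range by $\{n\}!/\{n\}!$.

Now substitute $\{n\}!=i^nq^{-n(n+1)/4}(q)_n$. The result has the required form if $\sum\epsilon_j\,\ell_j\otimes\ell_j\equiv0\pmod2$. This congruence holds separately for each of the following groups of factors.
\begin{itemize}
\item The four forms in $\Delta^2$ are congruent modulo $2$.
\item The eight forms involving $z$ are, modulo $2$, an affine image of $\mathbb F_2^3$, and every quadratic function sums to zero over $\mathbb F_2^3$.
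\item The remaining forms in (L) are congruent in pairs.
\end{itemize}
Thus $I_M(\ee(1/r))$ equals $f(1/r)$ up to a root of unity and fixed rational powers of $2$, $r$ and $\{1\}$. Raise this identity to a suitable power and apply the Galois automorphism $\ee(1/2r)\mapsto\ee(a/2r)$. This gives the inequalities. Finally, $I_M(\zeta)\equiv1\pmod{1-\zeta}$ for $\zeta$ of prime order, so $f\not\equiv0$.
\end{proof}

\section{Contours and hyperbolic structures}\label{s4}

Fix one of the finite sums in Proposition~\ref{state}. It remains to find a negative contour for it. From now on, the letter for a summation variable denotes the corresponding coordinate of $y$.

\subsection{The potential}

A factor $\{\ell(n)+m\}!^{\pm1}$ contributes $\pm\Lambda(\ell(\nu)+m+1,\ell(y))$ to the potential, and a factor $q^{P(n)}$ contributes $-2\nabla P(\nu)\cdot y$. Either term of $\{2e+1\}$ contributes $\pm2e$. We replace this by $2|e|$, and we still write $V$ for the resulting upper bound. Note that
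\[
\Lambda(\tfrac12,y)=0,\qquad\Lambda(0,y)=-\tfrac12|y|,\qquad\Lambda(1-\theta,y)=-\Lambda(\theta,y).
\]

We choose a base point $\nu^0(y)$. Its coordinate is $-\frac12$ for every color other than the $n_l$ in \eqref{book}. For those, put $u_l=2\nu_{n_l}+1$ and solve
\[
\pm u_{l-1}+a_lu_l\pm u_{l+1}=0,\qquad u_0=0,\quad u_{m+1}=1,
\]
with the signs of the chosen terms of $S$. Then $|u_l|<1$ for $1\le l\le m$, and $|u_1|=1/p$. Hence $Z(x)$ contributes $\pm2x/p$.

For the inner variable of each kernel we use the following table. The factorials with $\theta\in\{0,1\}$ are called \emph{walls}. To each wall we attach a \emph{distance} $d_l$, choosing the overall sign so that the distances have the stated sum.
\[
\begin{array}{c|c|c|c}
\text{kernel}&\text{base point}&\text{distances}&\text{sum}\\\hline
F,\ st\ge0&\nu_z=-2&\pm(Q_1-z,\ Q_2-z,\ z-Q_3,\ z-Q_4)&2|s|+2|t|\\
F,\ st<0&\nu_z=-3/2&\pm(T_1-z,\ T_2-z,\ z-T_3,\ z-T_4)&2|s|+2|t|\\
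U,\ j\ge0&\nu_k=0&\pm(k,\ 2i-k)&2|i|\\
U,\ j<0&\nu_k=-1/2&\pm(c+k,\ 2i-c-k)&2|i|
\end{array}
\]
Walls in a numerator have $\theta=0$, walls in a denominator have $\theta=1$, and all other factorials in a kernel have $\theta=\frac12$. The power of $q$ in $U$ contributes $-|j|$. Adding up gives
\begin{equation}\label{flat}
V(\nu^0(y),y)\le\sum_{\text{walls}}\min(d_l,0)-\sum_{\text{bindings}}\Big(v-\frac2p\Big)|x|\le0.
\end{equation}

To get strict negativity we study the gradient of $V$ in $\nu$ at $\nu^0$. We regard it as a closed one-form in $y$. A factorial in a kernel contributes $\pm\log(2\cosh\ell)\,d\ell$, or $\pm\log|2\sinh\ell|\,d\ell$ if it is a wall. A move (T) contributes $-2\sum m_e\,e\,de$.

\subsection{Fenchel--Nielsen coordinates}

Consider a kernel that removes $s$ and creates $t$. For $U$, these are $i,j$ in either order. A hyperbolic structure on the supporting subsurface has twists $\tau_s$ and $\tau_t$. Passing to the new decomposition adds a number $\delta_a$ to the twist coordinate of each boundary curve $a$. If $\tau_s=0$, the subsurface has a reflection symmetry, and $\tau_t=\delta_a=0$. For $U$, we take this as the normalization of the twist along $c$ in the intermediate decomposition. It differs from the usual normalization by a constant multiple of $L_c$.

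\begin{lemma}\label{FN}
Let $\gamma=\sum\gamma_e\,de$ be the gradient of one kernel, with its boundary variables treated as independent and nonzero. Suppose that all its distances are positive and that its inner component, $\gamma_z$ or $\gamma_k$, vanishes. Then $s,t\ne0$, and there is a hyperbolic structure on the subsurface with $L_e=4|e|$ for every curve $e$ involved, such that
\begin{equation}\label{gen}
\gamma=\tau_t\,d|t|-\tau_s\,d|s|+\sum_a\delta_a\,d|a|.
\end{equation}
\end{lemma}

\begin{proof}
Passing to the mirror structure reverses the right side of \eqref{gen}. So neither the sign of $\gamma$ nor the order of $s,t$ matters. Negating $s,a,b$ and replacing $z$ by $z-T_1$ exchanges the forms $z-T_i$ with the forms $z-Q_j$. This reduces the second row of the table to the first. Likewise $(k,j)\mapsto(2i-c-k,-j)$ reduces the fourth row to the third.

For $F$, we have
\begin{align*}
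\gamma={}&\sum_j\log|2\sinh(z-Q_j)|\,d(z-Q_j)-\sum_i\log(2\cosh(z-T_i))\,d(z-T_i)\\
&+\frac12\sum_{i,j}\log(2\cosh(Q_j-T_i))\,d(Q_j-T_i),
\end{align*}
with $1\le i,j\le4$. The inner equation is
\[
G(z):=\prod_j\sinh(z-Q_j)-\prod_i\cosh(z-T_i)=0.
\]
Put $w=2z-Q_3$, and
\[
u=\frac{\sinh(Q_1-z)\sinh(Q_2-z)}{\cosh(z-T_1)\cosh(z-T_2)}=\frac{\cosh(z-T_3)\cosh(z-T_4)}{\sinh(z-Q_3)\sinh z}.
\]
With $h(\cdot)=\cosh(\cdot-2t)-u\cosh(\cdot)$, these two equations become
\begin{align*}
h(w-2s)&=\cosh(a+c-b-d)+u\cosh(a+b-c-d),\\
-h(w)&=\cosh(b+c-a-d)+u\cosh Q_3.
\end{align*}
Write $C_e=\cosh2e$, and substitute them into the identity
\[
h(w)^2+h(w-2s)^2-2C_sh(w)h(w-2s)=-(1+u^2-2uC_t)\sinh^22s.
\]
Put $N_\pm=(C_s+\cosh2(a\pm b))(C_s+\cosh2(c\pm d))$. Since $e^{-\gamma_s}=u\sqrt{N_+/N_-}$, the result is
\[
C_t\sinh^22s=C_aC_d+C_bC_c+C_s(C_aC_c+C_bC_d)+\sqrt{N_+N_-}\cosh\gamma_s.
\]
This is the formula for the length of $t$ in a four-holed sphere with twist $\pm\gamma_s$ \cite{Ok}.

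For $U$, the inner equation is
\[
G(k):=e^{4j}\sinh k\sinh(2i-k)-\cosh(c+k)\cosh(2i-c-k)=0.
\]
Put $I_\pm=\cosh(2i\pm c)$, $J_\pm=\cosh(2j\pm c)$, and
\[
u=e^{2j}\frac{\sinh(2i-k)}{\cosh(2i-c-k)}=e^{-2j}\frac{\cosh(c+k)}{\sinh k}.
\]
Then
\[
e^{\gamma_i}=\frac{u^2I_-}{I_+},\qquad e^{\gamma_j}=e^{4i-2c-4k}\frac{J_+}{J_-},\qquad
e^{\gamma_c}=\frac{2\cosh(c+k)\cosh(2i-c-k)}{e^{2j}\cosh c}\sqrt{\frac{J_+J_-}{I_+I_-}}.
\]
Eliminating $\tanh k$ from the two expressions for $u$ gives $2\cosh2j\sinh2i=uI_-+u^{-1}I_+$. Hence
\[
\cosh2j\,|\sinh2i|=\sqrt{I_+I_-}\,\cosh(\gamma_i/2),
\]
which is the corresponding formula for a one-holed torus.

In both cases we have found a hyperbolic structure for which the $ds$-components of \eqref{gen} agree, taking $s=i$ for $U$. The right side of \eqref{gen} is closed, by Wolpert's theorem that $\sum dL_e\wedge d\tau_e$ does not depend on the pants decomposition \cite{Wol}. So along a branch of simple roots of $G$, the difference of the two sides is closed and has no $ds$-term. Its coefficients are therefore independent of $s$.

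The function $G$ is a combination of $1$ and $e^{\pm2z}$ (respectively $e^{\pm2k}$), and it is negative at both ends of the interval on which the distances are positive. Vary $s$ so as to shrink this interval. The two roots must merge before the interval disappears. It thus suffices to show that $\gamma=0$ at a double root, since then $\tau_s=0$ and both sides of \eqref{gen} vanish.

For $F$, write $G=-g\sinh^2(z-z_0)$. Evaluating at $Q_j$ and at $T_i+\pi\sqrt{-1}/2$ gives
\[
g\sinh^2(z_0-Q_j)=\prod_i\cosh(Q_j-T_i),\qquad g\cosh^2(z_0-T_i)=\prod_j\cosh(Q_j-T_i).
\]
Since $\sum T_i=\sum Q_j$, substitution gives $\gamma=0$.

For $U$, write $G=-g\sinh^2(k-k_0)$. The coefficients of $e^{\pm2k}$ give $g=2e^{2j}\sqrt{J_+J_-}$ and $\gamma_j=0$. Evaluating as before gives
\[
g\sinh^2k_0=I_-\cosh c,\quad g\cosh^2(c+k_0)=e^{4j}I_+\cosh c,\quad g\cosh^2(2i-c-k_0)=e^{4j}I_-\cosh c.
\]
Hence $\gamma_i=\gamma_c=0$.
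\end{proof}

We also need two estimates that are uniform in the hyperbolic structure, including its boundary lengths.

\begin{lemma}\label{Lip}
Fix a marking and an essential simple curve $\alpha$. Consider the region where the pants curves crossed by $\alpha$ have length at least a given positive number. There $\log\cosh(L_\alpha/2)$ is a Lipschitz function of all the lengths and of the twists along the crossed curves. The same holds for the logarithms of the matrix entries of the holonomy along an essential arc between seam points on the boundary, where the boundary curves met by the arc count as crossed.
\end{lemma}

\begin{proof}
The claim is clear for pants curves. Otherwise, straighten $\alpha$ into arcs perpendicular to the cuffs and segments along the cuffs. Its holonomy is a product of the nonnegative matrices
\[
\begin{pmatrix}\cosh(D/2)&\sinh(D/2)\\\sinh(D/2)&\cosh(D/2)\end{pmatrix},\qquad
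\begin{pmatrix}e^{T/2}&0\\0&e^{-T/2}\end{pmatrix},
\]
where $D$ is the length of an arc and $T$ is a signed length along a cuff. So it suffices that $\log\sinh(D/2)$ and $T$ be Lipschitz.

Take a pair of pants with half-lengths $A,B,C$. For the arcs from $A$ to $B$ and from $A$ to itself, $\sinh^2(D/2)$ equals
\[
\frac{\cosh C+\cosh(A-B)}{2\sinh A\sinh B}\quad\text{and}\quad\frac{\cosh^2B+\cosh^2C+2\cosh A\cosh B\cosh C}{\sinh^2A},
\]
respectively. The second arc ends at distance $\frac12\log\frac{\cosh C+e^A\cosh B}{\cosh C+e^{-A}\cosh B}$ from a seam. Each $T$ is a fixed linear combination of a twist, a length and such distances. These formulas give the claim.
\end{proof}

\begin{lemma}\label{flare}
Let $\phi$ be a pseudo-Anosov map of a bordered surface $\Sigma$, and let $\alpha$ be a nonperipheral essential simple curve. There is $k$ such that $L_{\phi^k\alpha}+L_{\phi^{-k}\alpha}\ge3L_\alpha$ for every hyperbolic structure with geodesic boundary.
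\end{lemma}

\begin{proof}
Fix a hyperbolic metric on the double of $\Sigma$. The complement of the union of the invariant laminations $\lambda^\pm$ consists of bounded discs and annuli around $\partial\Sigma$. So every complete geodesic meeting $\alpha$ crosses $\lambda^+$ or $\lambda^-$ transversally. The curves $\phi^{\pm k}\alpha$, with weights tending to zero, converge to $\lambda^\pm$.

By compactness there is a length $R$ with the following property. For every $K$ and all large $k$, each geodesic segment of length $R$ centered on $\alpha$ crosses $\phi^k\alpha\cup\phi^{-k}\alpha$ at least $K$ times. Along a closed geodesic $\mu$, the segments centered at its crossings with $\alpha$ overlap boundedly, because $\alpha$ has a collar. Hence, for one large $k$ and all $\mu$,
\[
i(\mu,\phi^k\alpha)+i(\mu,\phi^{-k}\alpha)\ge3\,i(\mu,\alpha).
\]
Weighted closed curves are dense among geodesic currents, and hyperbolic length is intersection with the Liouville current \cite{Bo}. Apply the inequality to the Liouville current of the doubled structure.
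\end{proof}

\subsection{Absence of approximate critical points}

For $\eta>0$, define a set $\cG_\eta(y)$ of \emph{modified gradients} as follows. In the gradient of $V$ at $\nu^0(y)$, for each wall with $|d_l|\le2\eta$, replace $\log|2\sinh d_l|$ by $\log(2\sinh d_l')$, where $d_l'\in(0,3\eta]$ is arbitrary. This set is closed and convex.

\begin{proposition}\label{nocrit}
There is $\eta>0$ such that $V(\nu^0(y),y)>-\eta$ implies $|g|\ge\eta$ for all $g\in\cG_\eta(y)$.
\end{proposition}

\begin{proof}
Otherwise, there is a sequence $\eta\to0$, with points $y$ satisfying $V(\nu^0(y),y)>-\eta$ and modified gradients that are $o(1)$. By \eqref{flat}, all distances exceed $-\eta$, so all modified distances are positive. In case (A) we consider only the moves on the fiber of one hyperbolic piece. In case (B) we consider the moves on the fibroid.

\emph{Step 1: each kernel is nearly critical.} Treat the variables of one kernel as independent. Its distances are independent linear forms, so a change of size $o(1)$ realizes the modified distances. This changes the $\log\cosh$ terms by $o(1)$.

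We next make the inner component exactly zero. For $U$, change $j$ by $o(1)$. For $F$, the eight forms $z-T_i$, $z-Q_j$ are coordinates subject only to $\sum(z-T_i)=\sum(z-Q_j)$. So we may add the same number to $d_1$ and $d_3$ while fixing the other six forms. Then $\log\sinh d_1$ and $\log\sinh d_3$ move in the same direction, and each needs to move by only $o(1)$.

After a further arbitrarily small perturbation, Lemma~\ref{FN} applies. It gives a hyperbolic structure on the subsurface whose lengths and gradient are within $o(1)$ of the given ones.

\emph{Step 2: a chain of hyperbolic surfaces.} At each stage of the sequence of moves, let $p_e$ be the part of the $e$-component of the modified gradient accumulated since the curve $e$ was created. In case (A) the stages are ordered cyclically. For a curve of the initial marking in case (B), let $p_e$ instead be minus the part still to be accumulated up to and including its removal.

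Define a hyperbolic structure $Y_m$ at stage $m$ by
\[
L_e=4|e|,\qquad\tau_e=\sgn(e)p_e,
\]
replacing zero lengths by positive ones of size $o(1)$. A move (T) changes $\tau_e$ by $-m_eL_e/2$. With the appropriate sign convention for twists, this is just the change of coordinates, so the structure is unchanged. When a curve $s$ is removed, we have $p_s=-\gamma_s+o(1)$, since the total gradient is $o(1)$. So by \eqref{gen}, the coordinates of $Y_m$ and $Y_{m+1}$ across a kernel are within $o(1)$ of the two sets of coordinates of the structure from Step 1. The only possible exceptions are twists along curves of length $o(1)$.

Pass to a subsequence so that the length of each curve in each $Y_m$ either tends to zero or is bounded below. In the first case we call the curve \emph{short}. Short curves do not cross, by the collar lemma. Cut a curve $\alpha$ along the boundary of the subsurface, and apply Lemma~\ref{Lip} to the pieces. If $\alpha$ crosses no short pants curve at stage $m$ or $m+1$, we get
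\begin{equation}\label{close}
L_\alpha(Y_{m+1})=L_\alpha(Y_m)+o(1).
\end{equation}
If the new curve $t$ is short in $Y_{m+1}$, then $s$ is not short in $Y_m$, by the collar lemma for the structure from Step 1. Then \eqref{close} shows that $t$ is short in $Y_m$. It follows that \eqref{close} applies to every short curve of $Y_m$. The same argument works backwards. Thus all the $Y_m$ have the same short curves, and the nonperipheral ones form a finite multicurve $\mathcal C$.

\emph{Step 3: case (A).} The last structure is the image of the first under the pseudo-Anosov monodromy $\phi$. So $\mathcal C$ is invariant under $\phi$, and is therefore empty. Then \eqref{close} gives $L_{\phi^{\pm k}\alpha}=L_\alpha+o(1)$ for every fixed $\alpha$ and $k$. Lemma~\ref{flare} now shows that $\alpha$ is short, a contradiction.

\emph{Step 4: case (B).} A homology sphere contains no closed nonorientable surface, so each book has a binding with $vp\ge3$. By \eqref{flat}, the curves of all such bindings are short. Hence $\mathcal C$ is nonempty, and each of its curves lies in the horizontal boundary of a page of each book.

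We claim that $\mathcal C$ is preserved by the involution $\iota$ exchanging the ends of the $I$-fibers of each original page. For two mirror curves $e,\bar e$, the gradient equation says that $\tau_e+\tau_{\bar e}=o(1)$. For a M\"obius binding we have $m=1$ and $a_1=2$ in \eqref{book}, and the gradient equations give $\tau_x=\pm(a_0-\frac12)L_x+o(1)$.

The twist $\tau_x$ of an $\iota$-invariant structure is also a fixed multiple of $L_x$. These two multiples change by the same amount when the seams are twisted. Both change sign under the reflection of the $I$-bundle, which takes $a_0$ to $1-a_0$. So they are equal. Thus $\iota$ preserves the coordinates up to $o(1)$, and the claim follows from Lemma~\ref{Lip}.

Let $N$ be the union of the original bindings and of neighborhoods of the vertical annuli and M\"obius bands bounded by $\mathcal C$, in both books. Then $N$ is Seifert fibered, and the curves of $\mathcal C$ are fibers. It is made of solid tori with $vp\ge2$. Hence each lift of one of them to the universal cover of $M$ meets at least two distinct lifts of the fibroid. The lifts of the fibroid are the edges of a tree, so a component $\widetilde N$ of the preimage of $N$ meets infinitely many of them.

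On the other hand, the stabilizer of $\widetilde N$ normalizes the infinite cyclic group generated by a fiber. Since $M$ is closed and hyperbolic, this cyclic group has finite index in the stabilizer. It acts cocompactly on $\widetilde N$ and preserves each lifted fiber. So $\widetilde N$ meets only finitely many lifts of the fibroid, a contradiction.
\end{proof}

\subsection{Construction of the contour}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\eta$ as in Proposition~\ref{nocrit}, and let $h>0$ be small. For each $y$ we define $\nu_y=\nu^0(y)+h\xi$. If $V(\nu^0(y),y)\le-\eta$, take $\xi=0$. Otherwise take $\xi=-g_*/|g_*|$, where $g_*$ is the point of $\cG_\eta(y)$ nearest to the origin.

In the second case, $\xi\cdot g\le-\eta$ for all $g\in\cG_\eta(y)$. Letting $d_l'\to0$ shows that $\epsilon_l\ell_l(\xi)\ge0$ for each wall with $|d_l|\le2\eta$. Thus $\theta_l$ moves into $[0,1]$ by some $u\ge0$ with $u=O(h)$. The contribution of this wall changes by
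\[
\int_0^u\log|2\sin(\pi t+id_l)|\,dt\le u\log(2\sinh3\eta).
\]
All other contributions have second derivatives in $\nu$ that are bounded uniformly in $y$. So in both cases, for small $h$,
\[
V(\nu_y,y)\le-\eta h+O(h^2)\le-\eta h/2.
\]

For bounded $\nu$, the function $V$ is uniformly Lipschitz in $y$. Hence $V(\nu_y,y')\le-\eta h/4$ for all $y'$ in a ball of fixed radius about $y$. If this radius is small, $\nu_y$ also satisfies \eqref{adm} at $y'$. Take a lattice of centers whose balls cover $\R^d$, and average the $\nu_y$ with a partition of unity made of translates of one function. This gives a bounded smooth map $\nu$ with bounded derivative. It satisfies \eqref{adm}, since that condition is convex.

Averaging increases the potential by at most $O(h^2)$. Indeed, a factorial involving an inner variable contributes $\Lambda(\theta,\cdot)$, where $\theta$ is $\theta_j$ or $1-\theta_j$ and lies within $O(h)$ of $[0,\frac12]$. The function $\Lambda$ is convex in $\theta$ on that interval. By \eqref{adm}, its second derivative is bounded on the parts that overshoot. Every other factorial has $\theta$ within $O(h)$ of a fixed point of $(0,1)$, and the remaining terms are affine in $\nu$.

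So for small $h$ the map $\nu$ is a negative contour. Theorem~\ref{criterion} and Proposition~\ref{state} now give Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AST} I. Agol, P. Storm, W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007).
\bibitem{AK} J. E. Andersen, R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014).
\bibitem{BD} S. Bettin, S. Drappeau, \emph{Modularity and value distribution of quantum invariants of hyperbolic knots}, Math. Ann. 382 (2022).
\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).
\bibitem{Bo} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).
\bibitem{CY} Q. Chen, T. Yang, \emph{Volume conjectures for the Reshetikhin--Turaev and the Turaev--Viro invariants}, Quantum Topol. 9 (2018).
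\bibitem{CS} M. Culler, P. Shalen, \emph{Volumes of hyperbolic Haken manifolds, I}, Invent. Math. 118 (1994).
\bibitem{Fa} L. Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. 34 (1995).
\bibitem{GK} S. Garoufalidis, R. Kashaev, \emph{Evaluation of state integrals at rational points}, Commun. Number Theory Phys. 9 (2015).
\bibitem{GL} S. Garoufalidis, T. L\^e, \emph{A survey of $q$-holonomic functions}, Enseign. Math. 62 (2016).
\bibitem{GZ} S. Garoufalidis, D. Zagier, \emph{Knots, perturbative series and quantum modularity}, SIGMA 20 (2024).
\bibitem{Ha} K. Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. 171 (2008).
\bibitem{HT} A. Hatcher, W. Thurston, \emph{A presentation for the mapping class group of a closed orientable surface}, Topology 19 (1980).
\bibitem{Hi1} K. Hikami, \emph{On the quantum invariant for the Brieskorn homology spheres}, Internat. J. Math. 16 (2005).
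\bibitem{Hi2} K. Hikami, \emph{Hecke type formula for unified Witten--Reshetikhin--Turaev invariants as higher-order mock theta functions}, Int. Math. Res. Not. (2007).
\bibitem{KL} L. Kauffman, S. Lins, \emph{Temperley--Lieb recoupling theory and invariants of 3-manifolds}, Princeton Univ. Press, 1994.
\bibitem{Ki} A. Kirillov, Jr., \emph{On an inner product in modular tensor categories}, J. Amer. Math. Soc. 9 (1996).
\bibitem{LZ} R. Lawrence, D. Zagier, \emph{Modular forms and quantum invariants of 3-manifolds}, Asian J. Math. 3 (1999).
\bibitem{LOS} J. Lovejoy, R. Osburn, M. Storzer, \emph{Bailey pairs, Eichler integrals and unified Witten--Reshetikhin--Turaev invariants}, arXiv:2605.15740.
\bibitem{Ma} T. Matsusaka, \emph{Hikami's observations on unified WRT invariants and false theta functions}, arXiv:2212.06337.
\bibitem{MY} J. Murakami, M. Yano, \emph{On the volume of a hyperbolic and spherical tetrahedron}, Comm. Anal. Geom. 13 (2005).
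\bibitem{NRS} N. Nekrasov, A. Rosly, S. Shatashvili, \emph{Darboux coordinates, Yang--Yang functional, and gauge theory}, Nuclear Phys. B Proc. Suppl. 216 (2011).
\bibitem{Oh1} T. Ohtsuki (ed.), \emph{Problems on invariants of knots and 3-manifolds}, Geom. Topol. Monogr. 4 (2002).
\bibitem{Oh2} T. Ohtsuki, \emph{On the asymptotic expansion of the quantum $SU(2)$ invariant at $q=\exp(4\pi\sqrt{-1}/N)$ for closed hyperbolic 3-manifolds obtained by integral surgery along the figure-eight knot}, Algebr. Geom. Topol. 18 (2018).
\bibitem{Ok} T. Okai, \emph{Effects of a change of pants decompositions on their Fenchel--Nielsen coordinates}, Kobe J. Math. 10 (1993).
\bibitem{PT} B. Ponsot, J. Teschner, \emph{Clebsch--Gordan and Racah--Wigner coefficients for a continuous series of representations of $U_q(sl(2,\R))$}, Comm. Math. Phys. 224 (2001).
\bibitem{Sa} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux $q$-diff\'erences}, in $D$-modules and microlocal geometry, de Gruyter, 1993.
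\bibitem{Sh} C. Shen, \emph{The Chen--Yang volume conjecture for long integral fillings of fundamental shadow links}, arXiv:2609.11839.
\bibitem{Wh} C. Wheeler, \emph{Quantum modularity for a closed hyperbolic 3-manifold}, arXiv:2308.03265.
\bibitem{Wol} S. Wolpert, \emph{On the Weil--Petersson geometry of the moduli space of curves}, Amer. J. Math. 107 (1985).
\bibitem{Wor} S. L. Woronowicz, \emph{Quantum exponential function}, Rev. Math. Phys. 12 (2000).
\end{thebibliography}
\end{document}
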